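# The Galois descent conjecture of Ausoni and Rognes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $T(n+1)$-localized algebraic $K$-theory satisfies descent along $T(n)$-local Galois extensions of commutative ring spectra, for every finite Galois group and every $n\ge 0$. This was conjectured by Ausoni and Rognes and was known for $p$-groups. We also prove that every faithful finite Galois extension of $p$-local commutative ring spectra satisfies descent at all positive heights, and we show that this is sharp.

## 1. Introduction

Blumberg and Mandell [BM] computed the homotopy groups of $K(\mathbb S)$ at odd primes in terms of those of $\mathbb S$, $\mathbb{CP}^\infty_{-1}$ and $K(\mathbb Z)$. The last ingredient is understood through Galois descent. Ausoni and Rognes [AR] proposed to understand $K(\mathbb S)$ itself in the same way, starting from the Galois extensions of the $K(n)$-local spheres. The first conjecture of their program is the required descent statement. We prove it here.

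Fix a prime $p$. Let $T(n)$ be the telescope of a $v_n$-self-map of a finite complex of type $n$, and put $T(0)=K(0)=H\mathbb Q$. A *commutative ring* means an $\mathbb E_\infty$-ring spectrum, and $G$ is always a finite group.

Following Rognes [Ro], a map $A\to B$ of commutative rings, with $G$ acting on $B$ over $A$, is *$G$-Galois* if the canonical maps $A\to B^{hG}$ and $B\otimes_AB\to\prod_GB$ are equivalences. It is *faithful* if $B\otimes_A-$ is conservative. The same definitions apply in $T(n)$-local or $K(n)$-local spectra. We say that the extension satisfies *descent at height $m$* if both maps
$$L_{T(m)}K(A)\longrightarrow L_{T(m)}\bigl(K(B)^{hG}\bigr)\longrightarrow \bigl(L_{T(m)}K(B)\bigr)^{hG}$$
are equivalences.

**Theorem A.** *For every $n\ge0$ and every finite group $G$, every $T(n)$-local $G$-Galois extension satisfies descent at height $n+1$.*

On modules over a $K(n)$-local ring, $T(n)$-localization and $K(n)$-localization agree. So Theorem A contains the $K(n)$-local statement, which is Conjecture 4.2 of [AR]. For example, for every open normal subgroup $U$ of the Morava stabilizer group $\mathbb G_n$,
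$$L_{T(n+1)}K(L_{K(n)}\mathbb S)\simeq\bigl(L_{T(n+1)}K(E_n^{hU})\bigr)^{h\mathbb G_n/U}.$$

We also settle the descent question for Galois extensions in the category of all spectra.

**Theorem B.**

1. *Every faithful $G$-Galois extension $A\to B$ satisfies descent at every height $m\ge2$.*
2. *If $A$ is $p$-local, it also satisfies descent at height $1$.*
3. *For every prime $\ell$, the map $\mathbb Z^{tC_{\ell^2}}\to\mathbb Z^{tC_\ell}$ is a faithful $C_\ell$-Galois extension. It fails descent at height $0$. If $\ell\ne p$, it also fails descent at height $1$.*

### Previous results

Thomason [Th] proved descent at height one for ordinary rings, under finiteness hypotheses. For ring spectra, the best previous results are the following.

- Clausen, Mathew, Naumann and Noel [CMNN1] proved descent at all heights *provided that* the transfer $K_0(B)\otimes\mathbb Q\to K_0(A)\otimes\mathbb Q$ is surjective. They verified this hypothesis for ordinary rings and in examples such as $KO\to KU$. Theorem B(1) and (2) remove the hypothesis, and B(3) shows that it can fail.
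- The same authors proved Theorem A for $p$-groups [CMNN2, Corollary 4.16]. They deduce it from a theorem about arbitrary actions on stable categories, which is false for other groups.
- Ben-Moshe, Carmeli, Schlank and Yanovski [BCSY] extended that theorem to $\pi$-finite $p$-groups and treated the higher cyclotomic extensions. They record the case of general finite groups as open [BCSY, §1.1].

Theorem A does not extend to hyperdescent for profinite groups [BHLS]. The papers [CMNN2, BCSY] use the convention $T(0)=\mathbb S[1/p]$. With that convention the case $n=0$ would be false, by Theorem B(3).

### Method

For ordinary rings one reduces to $p$-groups by a transfer argument, because a projective module of rank prime to $p$ is a unit in $K_0(A)_{(p)}$. This uses Zariski-local freeness, which has no analogue for perfect modules over nonconnective rings. Our replacement at positive heights is the following general result.

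**Theorem C.** *Let $n\ge1$ and let $\mathcal D$ be a small symmetric monoidal stable $\infty$-category. Let $R$ be a commutative $K(\mathcal D)$-algebra with $L_{T(n+1)}R\neq0$. Then there are a nonzero $T(n)$-local commutative ring $S$ and maps of commutative rings*
$$R\longrightarrow S\longleftarrow \mathrm{THH}(\mathcal D)$$
*such that the two resulting homomorphisms $K_0(\mathcal D)\to\pi_0S$ agree.*

Thus a failure of descent at height $n+1$ produces a point of the free loop space of $\operatorname{Spec}A$ at height $n$. We show that the monodromy around such a loop is unipotent. It therefore permutes the sheets of a finite cover through an element of $p$-power order, and this gives a contradiction.

Sections 3 and 4 carry this out. The case $n=0$ needs a different argument, given in Section 5. Sections 6 and 7 prove Theorem B(2) and B(3).

## 2. Preliminaries

Categories are $\infty$-categories. Small stable categories are idempotent complete, and their tensor products are exact in each variable. We write $K$ for nonconnective $K$-theory. Connective $K$-theory gives the same results at positive heights, since bounded above spectra are $T(m)$-acyclic for $m\ge1$. We often use that a module over a $T(m)$-acyclic ring is $T(m)$-acyclic.

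### Results used

**(F1) Purity** ([LMMT]; [CMNN2, Theorem A]). Let $\Lambda$ be an $\mathbb E_1$-ring. Then $K(\Lambda)$ is $T(m)$-acyclic in each of these cases:

- $m\ge2$ and $\Lambda$ is $T(m-1)\oplus T(m)$-acyclic;
- $m\geq 2$ and $\Lambda$ is commutative and $T(m-1)$-acyclic;
- $m=1$, $\Lambda$ is $T(1)$-acyclic, and $p$ is nilpotent in $\pi_0\Lambda$.

**(F2) Descent for $p$-groups** [CMNN2, Theorem C]. Let a finite $p$-group $P$ act on a small stable category $\mathcal E$ with $L_n^f$-local mapping spectra. Then $L_{T(n+1)}K(\mathcal E^{hP})\simeq (L_{T(n+1)}K(\mathcal E))^{hP}$.

**(F3) May nilpotence** ([MNN]; [LMMT, Lemma 2.3]). If a nonzero integer vanishes in $\pi_0$ of a commutative ring, then that ring is $T(m)$-acyclic for all $m$.

**(F4) Trace methods.** The cyclotomic trace is lax symmetric monoidal [BGT]. For a connective $\mathbb E_1$-ring $\Lambda$, the fiber of $K(\Lambda)/p\to\mathrm{TC}(\Lambda)/p$ agrees with the corresponding fiber for $\pi_0\Lambda$ [DGM]. For a connective cyclotomic spectrum $X$, there is a fiber sequence
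$$\mathrm{TC}(X)/p\to X^{hS^1}/p\to X^{tS^1}/p$$
[NS]. The functor $\mathrm{TC}/p$ preserves all colimits of connective cyclotomic spectra [CMM, §2.2].

**(F5) Galois theory** ([Ro, §§6–7]; [Ma]). In a Galois extension, $B$ is a dualizable $A$-module. A $T(n)$-local Galois extension is faithful, by Tate vanishing [Ku]. For a faithful extension and $H\le G$, the map $B^{hH}\to B$ is a faithful $H$-Galois extension. Moreover $\mathrm{Mod}_A\simeq\mathrm{Mod}_B^{hG}$, with modules taken $T(n)$-locally in the $T(n)$-local case.

### Dualizable modules

Let $n\geq1$ and let $A$ be a $T(n)$-local commutative ring. Write $\mathcal M_A$ for the category of $T(n)$-local $A$-modules and $\mathcal D_A$ for its dualizable objects. Fix a finite complex $F$ of type $n$. The next lemma is essentially [CMNN2, Proposition 4.15].

**Lemma 2.1.** *If $M\in\mathcal D_A$, then $M\otimes F\in\mathrm{Perf}(A)$. The quotient $\mathcal D_A/\mathrm{Perf}(A)$ is $L_{n-1}^f$-local.*

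*Proof.* The object $A\otimes F$ is a compact generator of $\mathcal M_A$. The object $M\otimes F$ is compact, so it lies in the thick subcategory generated by $A\otimes F$. Hence $F$ annihilates the quotient, which is also $p$-local. ∎

So the cofiber of $K(A)\to K(\mathcal D_A)$ is, naturally in $A$, a module over $K(L^f_{n-1}\mathbb S)$. This ring is $T(n+1)$-acyclic by (F1), and its modules are closed under homotopy fixed points. In Theorem A for $n\geq 1$, we may therefore replace $K(A)$ and $K(B)$ by $K(\mathcal D_A)$ and $K(\mathcal D_B)$.

### Reduction to geometric fixed points

This reduction follows [CMNN1, CMNN2]. Let $G$ act on a small symmetric monoidal stable category $\mathcal E$. There is a commutative algebra $K_G$ in genuine $G$-spectra with $(K_G)^H=K(\mathcal E^{hH})$, whose transfers are induced by the adjoints of the restriction functors ([BGS]; [CMNN2, §2]).

**Lemma 2.2.** *Let $m\ge1$. If $\Phi^HK_G$ is $T(m)$-acyclic for all $1\ne H\le G$, then both maps*
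$$K(\mathcal E^{hG})\to K(\mathcal E)^{hG}\to(L_{T(m)}K(\mathcal E))^{hG}$$
*are $T(m)$-equivalences. Conversely, if the composite is a $T(m)$-equivalence and $G\neq1$, then $\Phi^GK_G$ is $T(m)$-acyclic.*

*Proof.* The cofiber of the transfer $K(\mathcal E)_{hG}\to K(\mathcal E^{hG})$ is the ring $J=(\widetilde EG\otimes K_G)^G$. The spectrum $K(\mathcal E)^{tG}$ is a $J$-algebra, and so is $\Phi^GK_G$ if $G\ne 1$. The norm map $K(\mathcal E)_{hG}\to(L_{T(m)}K(\mathcal E))^{hG}$ is a $T(m)$-equivalence [Ku].

Under the first hypothesis, all geometric fixed points of $T(m)\otimes\widetilde EG\otimes K_G$ vanish. So $J$ and $K(\mathcal E)^{tG}$ are $T(m)$-acyclic, which gives the first claim. Under the second hypothesis the transfer is a $T(m)$-equivalence, so $J$ and $\Phi^GK_G$ are acyclic. ∎

Take $\mathcal E=\mathcal D_B$ for Theorem A with $n\ge1$, and $\mathcal E=\mathrm{Perf}(B)$ otherwise. By (F5), $\mathcal E^{hG}$ is $\mathcal D_A$ or $\mathrm{Perf}(A)$ respectively, and our hypotheses pass to the extensions $B^{hH}\to B$. To prove descent at height $m\geq1$, it therefore suffices to show that
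$$R=\Phi^GK_G$$
is $T(m)$-acyclic whenever $G\neq1$. This is a commutative $K(\mathcal E^{hG})$-algebra. The class $[B^{hH}]$ is the transfer of the unit from $H$, so
$$[B^{hH}]=0\ \text{ in }\pi_0R\quad\text{for every proper subgroup }H<G.\tag{$*$}$$

## 3. From $K$-theory to topological Hochschild homology

The auxiliary ring $Q$ in this section will be $\mathbb S$ except in Section 6.

**Lemma 3.1.** *Let $X$ be a connective commutative algebra in cyclotomic spectra, let $Q$ be a connective $\mathbb E_2$-ring, and let $m\ge 1$. If the $K$-theory of the underlying ring $X\otimes Q$ is $T(m)$-acyclic, then so is $\mathrm{TC}(X\otimes\mathrm{THH}(Q))$.*

*Proof.* The ring $\mathrm{THH}(X)$ is the free commutative ring with $S^1$-action on the underlying ring of $X$ [NS, §IV.2]. So the identity of $X$ extends to an $S^1$-equivariant map of commutative rings $\mathrm{THH}(X)\to X$. We do not need this map to be cyclotomic.

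Put $Y=X\otimes\mathrm{THH}(Q)$. We obtain ring maps
$$K(X\otimes Q)\to\bigl(\mathrm{THH}(X)\otimes\mathrm{THH}(Q)\bigr)^{hS^1}\to Y^{hS^1}\to Y^{tS^1}.$$
The last two rings are therefore $T(m)$-acyclic. Now apply the fiber sequence in (F4). ∎

Let $\mathcal D$ be a small symmetric monoidal stable category. Let $\widetilde{\mathcal D}$ be the category of compact objects in the category of additive functors $\mathcal D^{op}\to\mathrm{Sp}$, with Day convolution. This is the free stable category on the *additive* category $\mathcal D$. The Yoneda functor $y\colon\mathcal D\to\widetilde{\mathcal D}$ satisfies
$$\operatorname{map}(yM,yN)=\tau_{\ge0}\operatorname{map}(M,N).$$
The identity of $\mathcal D$ extends to an exact symmetric monoidal functor $\widetilde{\mathcal D}\to\mathcal D$, which is surjective on $K_0$.

For a finite set $\sigma$ of objects of $\mathcal D$, let $\Lambda_\sigma$ be the endomorphism ring of their sum. The functor $\widetilde{\mathcal D}\to\mathcal D$ is the filtered colimit of the functors
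$$\mathrm{Perf}(\tau_{\ge0}\Lambda_\sigma)\to\mathrm{Perf}(\Lambda_\sigma).$$
Hence $\mathrm{THH}(\widetilde{\mathcal D})$ is connective. Also $\mathrm{THH}(\widetilde{\mathcal D})\to\mathrm{THH}(\mathcal D)$ is a $T(n)$-equivalence for $n\ge1$, because the cyclic bar construction preserves $T(n)$-equivalences of rings.

Now let $R$ be a commutative $K(\mathcal D)$-algebra. Put
$$k=\tau_{\ge0}K(\widetilde{\mathcal D}),\qquad r=\tau_{\ge0}R,$$
and give both the trivial cyclotomic structure. The functor $\mathrm{TC}$ is right adjoint to the symmetric monoidal functor that assigns this structure. So the cyclotomic trace is adjoint to a map $k\to\mathrm{THH}(\widetilde{\mathcal D})$ of commutative algebras in cyclotomic spectra. Define
$$X_R=\mathrm{THH}(\widetilde{\mathcal D})\otimes_k r.$$
This is a connective commutative algebra in cyclotomic spectra.

**Lemma 3.2.** *For $n\ge1$, the ring $L_{T(n)}X_R$ receives maps of commutative rings from $R$ and from $\mathrm{THH}(\mathcal D)$. They induce the same map on $K_0(\mathcal D)$.*

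*Proof.* The maps $r\to R$ and $\mathrm{THH}(\widetilde{\mathcal D})\to\mathrm{THH}(\mathcal D)$ are $T(n)$-equivalences, which gives the two maps. They agree on $\pi_0k$, and $\pi_0k$ surjects onto $K_0(\mathcal D)$. ∎

**Lemma 3.3.** *Let $Q$ be a connective $\mathbb E_1$-ring. Suppose that $m\ge2$, or that $m=1$ and $p$ is nilpotent in $\pi_0Q$. Then*
$$K(\widetilde{\mathcal D}\otimes \mathrm{Perf}(Q))\otimes_kr\longrightarrow\mathrm{TC}(X_R\otimes\mathrm{THH}(Q))$$
*is a $T(m)$-equivalence.*

*Proof.* The map is defined with any connective $k$-module in place of $r$. By (F4), both sides preserve colimits in that module after reduction mod $p$. So it suffices to treat the module $k$, where the map is the cyclotomic trace of $\widetilde{\mathcal D}\otimes\mathrm{Perf}(Q)$. Passing to filtered colimits, again by (F4), it suffices to treat the cyclotomic trace of the connective rings $\Lambda=\tau_{\geq0}\Lambda_\sigma\otimes Q$.

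By (F4) we may replace $\Lambda$ by $\pi_0\Lambda$. Both $K(\pi_0\Lambda)$ and $\mathrm{TC}(\pi_0\Lambda)$ are modules over $K(\mathbb Z)$. When $m=1$ they are modules over some $K(\mathbb Z/p^j)$. In either case they are $T(m)$-acyclic by (F1). ∎

**Proof of Theorem C.** Take $S=L_{T(n)}X_R$. By Lemma 3.2, we only need to show $S\ne0$. Suppose that $X_R$ is $T(n)$-acyclic. Then $K(X_R)$ is $T(n+1)$-acyclic by (F1), and so is $\mathrm{TC}(X_R)$ by Lemma 3.1. But Lemma 3.3 with $Q=\mathbb S$ gives
$$L_{T(n+1)}\mathrm{TC}(X_R)\simeq L_{T(n+1)}r\simeq L_{T(n+1)}R\ne0.\qquad∎$$

## 4. Monodromy and descent at heights at least two

Let $n\ge1$ and let $A$ be a $T(n)$-local commutative ring. In the two lemmas below, tensor products are $T(n)$-local.

By Lemma 2.1 and the localization sequence for $\mathrm{THH}$,
$$L_{T(n)}\mathrm{THH}(\mathcal D_A)\simeq L_{T(n)}\mathrm{THH}(A)= A\otimes_{A\otimes A}A=:\mathcal H.$$
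Let $\mu\colon A\otimes A\to A$ be the multiplication. The pushout $\mathcal H$ comes with maps $i_0,i_1\colon A\to\mathcal H$ and a homotopy $i_0\mu\simeq i_1\mu$. Restricting this homotopy to the two factors of $A\otimes A$ gives two homotopies $h,h'\colon i_0\simeq i_1$. The loop $h'^{-1}h$ defines a symmetric monoidal automorphism $\gamma$ of the base change functor $i_0^*\colon\mathcal M_A\to\mathcal M_{\mathcal H}$, called the *monodromy*.

The following description of the Chern character is well known [TV, BZN]. We check it in the setting we need.

**Lemma 4.1.** *For $M\in\mathcal D_A$, the image of $[M]$ in $\pi_0\mathcal H$ is the trace of $\gamma_M\colon i_0^*M\to i_0^*M$.*

*Proof.* The spectrum $\mathrm{THH}(\mathcal D_A)$ is the dimension of the dualizable category $\mathrm{Ind}(\mathcal D_A)$. The image of $[M]$ is the map on dimensions induced by the functor $\mathrm{Sp}\to\mathrm{Ind}(\mathcal D_A)$ that sends $\mathbb S$ to $M$ [HSS]. Tensoring with $\mathrm{Sp}_{T(n)}$ localizes dimensions. By Lemma 2.1, it turns $\mathrm{Ind}(\mathcal D_A)$ into $\mathcal M_A$.

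The category $\mathcal M_A$ is self-dual over $\mathrm{Sp}_{T(n)}$. Its coevaluation is $\mu_*A\in\mathcal M_{A\otimes A}$, and its evaluation sends $N$ to the underlying spectrum of $\mu^*N$. So the map on dimensions is the composite
$$L_{T(n)}\mathbb S\to M\otimes_AM^\vee=\mu^*(M\boxtimes M^\vee)\to\mu^*\mu_*A=\mathcal H.$$
The first map is the coevaluation of $M$. The second is $\mu^*$ applied to the adjoint of the evaluation of $M$.

Use the base change equivalence $\mu^*\mu_*\simeq i_{0*}i_1^*$. The composite then corresponds to
$$\mathcal H\xrightarrow{\ \mathrm{coev}\ } i_0^*M\otimes_{\mathcal H} i_0^*M^\vee\xrightarrow{\ h\otimes h'\ }i_1^*M\otimes_{\mathcal H} i_1^*M^\vee\xrightarrow{\ \mathrm{ev}\ }\mathcal H,$$
which is the trace of $h'^{-1}h$ on $i_0^*M$. ∎

**Lemma 4.2.** *Let $C$ be a commutative algebra in $\mathcal D_A$. Suppose that $B\otimes_AC\simeq B^{d}$ as commutative $B$-algebras, where $d\geq1$ and $B$ is a faithful commutative algebra in $\mathcal M_A$. Assume that either*

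*(a) $p\nmid d$, or*

*(b) $C$ is a perfect $A$-module.*

*Then $[C]$ has nonzero image in $\pi_0S$ for every nonzero $T(n)$-local commutative $\mathcal H$-algebra $S$.*

*Proof.* We may replace $S$ by any nonzero $T(n)$-local commutative $S$-algebra. Regard $S$ as an $A$-algebra through $i_0$, and replace it by $S\otimes_AB$. Then $S\otimes_AC\simeq S^d$.

The monodromy is an $S$-algebra automorphism of $S^d$. After passing to a nonzero direct factor of $S$, its matrix over $\pi_0S$ is that of a permutation $\sigma\in\Sigma_d$. By Lemma 4.1, the image of $[C]$ is the number of fixed points of $\sigma$. The map $\mathbb Z\to\pi_0S$ is injective by (F3). So it suffices to show that $\sigma$ has a fixed point.

Consider the modules $M$ for which some power of $\gamma_M-1$ is zero on $\pi_*(S\otimes_AM)$. By naturality they form a thick subcategory. It contains $A$, since $\gamma_A$ is the identity. Hence it contains every perfect $A$-module.

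In case (b), it follows that $\sigma-1$ is nilpotent on $\mathbb Z^d\subset(\pi_0S)^d$. So $\sigma=1$.

In case (a), use the module $C\otimes F$, which is perfect by Lemma 2.1. We find that $\sigma-1$ is nilpotent on $\pi_*(S\otimes F)^d$. The group $\pi_*(S\otimes F)$ is nonzero and $p$-power torsion, so it contains $\mathbb Z/p$. Hence $\sigma-1$ is nilpotent on $(\mathbb Z/p)^d$, and $\sigma$ has $p$-power order. Since $p\nmid d$, it has a fixed point. ∎

**Proof of Theorem A for $n\ge1$.** Let $G\ne1$ and $R=\Phi^GK_G$. If $G$ is a $p$-group, then $R$ is $T(n+1)$-acyclic by (F2) and Lemma 2.2.

Otherwise a Sylow $p$-subgroup $P$ is proper. Put $C=B^{hP}$. Since $B$ is dualizable, $B\otimes_AC\simeq\prod_{G/P}B$, and $C$ is dualizable by (F5). By $(*)$, we have $[C]=0$ in $\pi_0R$. If $L_{T(n+1)}R\ne0$, Theorem C gives a nonzero $T(n)$-local commutative $\mathcal H$-algebra in which $[C]=0$. This contradicts Lemma 4.2(a). ∎

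**Proposition 4.3.** *Let $A\to B$ be a faithful $G$-Galois extension in spectra, and let $n\ge1$. Then $[B]$ is nonzero in every nonzero $T(n)$-local commutative $\mathrm{THH}(A)$-algebra.*

*Proof.* Such a ring is an algebra over $\mathrm{THH}(L_{T(n)}A)$. The algebra $L_{T(n)}A\otimes_AB$ is perfect and faithful over $L_{T(n)}A$, and it splits after base change to itself. Apply Lemma 4.2(b). ∎

**Proof of Theorem B(1).** For $G\ne1$ we have $[B]=0$ in $\pi_0\Phi^GK_G$. Theorem C and Proposition 4.3, with $n=m-1$, show that $\Phi^GK_G$ is $T(m)$-acyclic. ∎

## 5. Rational ring spectra

The case $n=0$ rests on the following statement.

**Proposition 5.1.** *Let $A\to B$ be a map of rational commutative rings which splits as a map of $A$-modules. Let $L$ be an invertible $A$-module with $B\otimes_AL\simeq B$. Then $[L]-1$ is nilpotent in $\pi_0L_{T(1)}K(A)$.*

We will cut $\mathrm{Perf}(A)$ into finitely many pieces. On each piece we will connect $L$ to an even suspension of the unit by a family over $\mathbb Q[t]$.

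### Charts

Write $\mathrm{Thick}(M)$ for the thick subcategory generated by a module $M$. Write $\langle C\rangle$ for the thick tensor ideal generated by $C$ in the category of all modules.

A *chart* is a triple $(U,M,C)$, where $U$ is a commutative $A$-algebra, $M$ is a perfect $U$-module, and $C$ is a commutative $U$-algebra. We require that $M\in\langle C\rangle\subset\mathrm{Mod}_U$, that $C\otimes_AL\simeq C$, and that $C$ has a unit in degree two. For example, $(A,A,B[\beta^{\pm1}])$ with $|\beta|=2$ is a chart.

Within a chart, unadorned tensor products are over $U$. A $C$-module is *free of rank $(a|b)$* if it is equivalent to $C^a\oplus\Sigma C^b$.

**Lemma 5.2.** *Let $(U,M,C)$ be a chart. Let $v\colon N\to Y$ be a map of perfect $U$-modules which become free over $C$, with $N$ of total rank one. Then there are charts $(U,M',C')$ and $(U'',M'',C'')$ such that:*

1. *$U''$ is a $U$-algebra, and $C'$ and $C''$ are $C$-algebras;*
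2. *there is an exact sequence of $\mathrm{Perf}(U)$-linear categories*
$$\mathrm{Thick}(M')\to\mathrm{Thick}(M)\to\mathrm{Thick}(M'');$$
3. *$v$ is null over $C'$ and split injective over $C''$, and its cofiber is free over both.*

*Proof.* After a shift, $C\otimes v$ is a map $C\to C^a\oplus\Sigma C^b$. Call its components $f_1,\dots,f_a\in\pi_0C$ and $\alpha_1,\dots,\alpha_b\in\pi_{-1}C$. Free commutative $\mathbb Q$-algebras are polynomial on even classes and exterior on odd classes. So we can form the commutative rings
$$C_1=C\otimes_{\mathbb Q[f_1,\dots,f_a]}\mathbb Q,\qquad C'=C_1\otimes_{\Lambda_{\mathbb Q}(\alpha_1,\dots,\alpha_b)}\mathbb Q .$$
The module $C_1$ is the Koszul complex $C/(f_1,\dots,f_a)$. The exterior algebra has a finite filtration by shifts of $\mathbb Q$, so $C_1\in\langle C'\rangle$.

Let $Z$ be the cofiber of $v$. Over $C'$, the map $v$ is null and $Z$ is free of rank $(a|b+1)$. Over $C[f_i^{-1}]$, the map $v$ is split injective and $Z$ is free of rank $(a-1|b)$.

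The Schur functor $\mathbf S_\lambda$ is nonzero on a rational super vector space of dimension $(s|s')$ exactly when $\lambda_{s+1}\le s'$ [De, §1]. Let $\lambda$ be the rectangle with $a$ rows and $b+1$ columns, and put $W=\mathbf S_\lambda(Z)\in\mathrm{Perf}(U)$. If $a=0$, this means $W=U$. Then
$$C'\otimes W\text{ is free of positive total rank},\qquad C[f_i^{-1}]\otimes W=0 .$$
Let $U''$ be the finite localization of $U$ that kills $W$, and put
$$M'=M\otimes W,\qquad M''=U''\otimes M,\qquad C''=\prod_i\,(U''\otimes C)[f_i^{-1}].$$
Statement (2) is the usual finite localization sequence, and (1) and (3) hold by construction. It remains to check the ideal condition for the two charts.

The perfect $C$-module $C\otimes W$ is annihilated by a power $f_i^j$ of each $f_i$. So it is a retract of $C/(f_1^j,\dots,f_a^j)\otimes W$, which lies in $\langle C_1\rangle$. Hence
$$M'\in\langle C\otimes W\rangle\subset\langle C_1\rangle\subset\langle C'\rangle .$$

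Since $U''\otimes W=0$, we have $U''\otimes C'=0$, and so $U''\otimes C_1=0$. Put $D=U''\otimes C$. All the Koszul complexes $D/(f_1^j,\dots,f_a^j)$ vanish. Therefore $D$ is the limit of the finite Čech diagram of its localizations at nonempty products of the $f_i$. Each of these is a $C''$-module. Thus $M''\in\langle D\rangle\subset\langle C''\rangle$. ∎

The next lemma is a version with supports of Mathew's descent theorem [Ma, §3].

**Lemma 5.3.** *Let $(U,M,C)$ be a chart. Let $\mathcal K\subset\mathrm{Mod}_U$ be the localizing subcategory generated by $M$, and put $C^\bullet=C^{\otimes(\bullet+1)}$. Then*
$$\mathcal K\simeq\operatorname{Tot}\mathrm{Mod}_{C^\bullet}(\mathcal K).$$

*Proof.* We check the hypotheses of the Barr–Beck–Lurie theorem [Lu, §4.7]. The functor $M\otimes-$ on $\mathcal K$ is conservative and preserves limits. Since $M\in\langle C\rangle$, the functor $C\otimes-$ is also conservative.

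Let $N^\bullet$ be a cosimplicial object of $\mathcal K$ such that $C\otimes N^\bullet$ is split. The modules $V$ for which the Tot tower of $V\otimes N^\bullet$ is pro-constant form a thick tensor ideal. It contains $C$, hence $M$. Exact functors preserve the limits of pro-constant towers. So the map $C\otimes\operatorname{Tot}N^\bullet\to\operatorname{Tot}(C\otimes N^\bullet)$, with limits formed in $\mathcal K$, becomes an equivalence after tensoring with $M$. It is therefore an equivalence. ∎

### Proof of Proposition 5.1

*Step 1: choice of charts.* The module $L$ is a retract of a finite cell $A$-module $Y_1$. Collapsing the cells one at a time gives cofiber sequences
$$\Sigma^{d_j}A\xrightarrow{u_j}Y_j\to Y_{j+1}\quad(1\le j\le s),\qquad Y_{s+1}=0 .$$
Let $v_j\colon L\to Y_j$ be the induced maps.

Start with the chart $(A,A,B[\beta^{\pm1}])$. For $j=s,\dots,1$, apply Lemma 5.2 on every current chart to the dual attaching map $\Sigma^{-d_j-1}A\to Y_{j+1}^\vee$, whose cofiber is $Y_j^\vee$. This makes all the $Y_j$ free. Then apply the lemma to each $v_j$.

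We obtain finitely many charts, on each of which every $v_j$ is null or split injective over $C$. By the localization sequences, it suffices to prove that $L\otimes-$ acts as the identity on $\pi_*L_{T(1)}K(\mathrm{Thick}(M))$ for each of these charts. Fix one of them. We may assume $C\neq0$, since otherwise $M=0$.

*Step 2: a trivialization that is invariant up to homotopy.* Over $C$, the map $v_1$ is split injective and $v_{s+1}$ is null. Choose $j$ such that $v_j$ is split injective and $v_{j+1}$ is null. Then over $C$ we have $v_j\simeq u_jg$ for some map
$$g\colon C\otimes_AL\to\Sigma^{d_j}C .$$
This is a split injection between free modules of total rank one, so it is an equivalence. The integer $d_j$ is even, since odd elements of $\pi_*C$ square to zero. Also $u_j\simeq v_jg^{-1}$ is split injective over $C$.

The maps $u_j$ and $v_j$ are defined over $U$. So the two pullbacks $g_0,g_1$ of $g$ to $C\otimes C$ satisfy $u_jg_0\simeq v_j\simeq u_jg_1$. Hence $g_0\simeq g_1$.

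Put $L'=\Sigma^{-d_j}L$. It defines a point of $\operatorname{Tot}B\mathrm{GL}_1(C^\bullet)$. Its image in $\operatorname{Tot}B\bigl((\pi_0C^\bullet)^\times\bigr)$ is represented by the $1$-cocycle $g_1g_0^{-1}=1$. So this point lifts to $\operatorname{Tot}B\mathrm{SL}_1(C^\bullet)$, where $\mathrm{SL}_1\subset\mathrm{GL}_1$ is the identity component.

*Step 3: raising to the power $t$.* For a rational commutative ring $D$, let
$$\widehat{\mathbb G}_m(D)=\operatorname*{colim}_i\ \operatorname{Map}_{\mathrm{CAlg}_{\mathbb Q}}\bigl(\mathbb Q[z]/(z-1)^i,\,D\bigr)$$
be the group of $D$-points of the ordinary formal multiplicative group. It maps to $\mathrm{GL}_1(D)=\operatorname{Map}_{\mathrm{CAlg}_{\mathbb Q}}(\mathbb Q[z^{\pm1}],D)$.

The fiber over $z$ is the colimit, along multiplication by $z-1$, of the spaces of nullhomotopies of $(z-1)^i$. It is contractible if $z-1$ is nilpotent, and empty otherwise. So $\widehat{\mathbb G}_m(D)$ is a union of components of $\mathrm{GL}_1(D)$, and it contains $\mathrm{SL}_1(D)$.

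The power series $z^t=\sum_i\binom ti(z-1)^i$ is an endomorphism of the formal multiplicative group over $\mathbb Q[t]$. It gives a natural homomorphism $\mathrm{SL}_1(D)\to\mathrm{GL}_1(D[t])$, which is trivial at $t=0$ and is the inclusion at $t=1$. Applying it to the lift from Step 2 gives
$$\mathcal L\in\operatorname{Tot}B\mathrm{GL}_1(C^\bullet[t]),\qquad \mathcal L|_{t=0}\simeq C^\bullet,\qquad\mathcal L|_{t=1}\simeq C^\bullet\otimes_A L'.$$

*Step 4: homotopy invariance.* Apply Lemma 5.3 to the charts $(U,M,C)$ and $(U[t],M[t],C[t])$. Tensoring with $\mathcal L$ then defines an autoequivalence of the localizing subcategory generated by $M[t]$. It restricts to an autoequivalence $\Psi$ of the compact objects,
$$\mathrm{Thick}(M[t])=\mathrm{Thick}(M)\otimes_{\mathbb Q}\mathrm{Perf}(\mathbb Q[t]).$$
Let $\iota\colon\mathrm{Thick}(M)\to\mathrm{Thick}(M[t])$ be base change. Then
$$\mathrm{ev}_0\Psi\iota\simeq\mathrm{id},\qquad \mathrm{ev}_1\Psi\iota\simeq L'\otimes_A-.$$

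On $\mathbb Q$-linear categories, $K/p$ is $\mathbb A^1$-invariant [Ta]. So $\mathrm{ev}_0$ and $\mathrm{ev}_1$ induce the same map on $L_{T(1)}K$, and $L'$ acts as the identity. Even suspensions also act as the identity, so $L$ does too. ∎

### Descent

**Proposition 5.4.** *Let $A\to B$ be a $G$-Galois extension of rational commutative rings, with $G\ne1$. Every commutative $K(A)$-algebra $R$ satisfying $(*)$ is $T(1)$-acyclic.*

*Proof.* The functor $V\mapsto(B\otimes_{\mathbb Q}V)^{hG}$ from finite-dimensional rational representations of $G$ to $\mathrm{Perf}(A)$ is symmetric monoidal, by (F5). It sends $\mathbb Q[G/H]$ to $B^{hH}$.

By Artin's induction theorem, $|G|$ times the trivial representation is an integral combination of the $\mathbb Q[G/H]$ with $H$ cyclic. If $G$ is not cyclic, $(*)$ gives $|G|=0$ in $\pi_0R$, and (F3) applies.

Suppose that $G$ is cyclic of order $d$. Put $A'=A\otimes_{\mathbb Q}\mathbb Q(\zeta_d)$ and $B'=B\otimes_AA'$. The characters of $G$ decompose $B'$ into $d$ invertible $A'$-modules, each of which is trivial over $B'$. By Proposition 5.1, the element $x=[B]-d$ satisfies $x^N=0$ in $\pi_0L_{T(1)}K(A')$ for some $N$.

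The $A$-module $A'$ is free of rank $c=[\mathbb Q(\zeta_d):\mathbb Q]$. The transfer therefore gives $c\,x^N=0$ in $\pi_0L_{T(1)}K(A)$. By $(*)$, the element $x$ maps to $-d$ in $\pi_0R$. So $c\,d^N=0$ in $\pi_0L_{T(1)}R$, and (F3) applies again. ∎

Taking $R=\Phi^GK_G$ proves Theorem A for $n=0$. This completes the proof of Theorem A.

## 6. Height one for $p$-local rings

**Proof of Theorem B(2).** Let $A$ be $p$-local and $G\ne1$. Put $\mathcal D=\mathrm{Perf}(A)$ and $R=\Phi^GK_G$, and use the notation of Section 3. By $(*)$, Lemma 3.2 and Proposition 4.3, the ring $X_R$ is $T(1)$-acyclic.

For an $\mathbb E_1$-ring $\Lambda$, put
$$\mathcal F(\Lambda)=K(A\otimes\Lambda)\otimes_kr .$$
This functor is lax symmetric monoidal, preserves filtered colimits, and has localization sequences. Since $R$ is an $\mathcal F(\mathbb S)$-algebra, it suffices to show that $\mathcal F(\mathbb S)$ is $T(1)$-acyclic. We use the fiber sequence
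$$\mathcal F(\mathrm{End}(\mathbb S/p))\to\mathcal F(\mathbb S)\to\mathcal F(\mathbb S[1/p]).$$

The third term is a commutative algebra over $K(A[1/p])$, and $A[1/p]$ is rational. The classes $[B^{hH}]$ for proper $H$ lift to $\pi_0k$ and vanish in $\pi_0r$. So the third term satisfies $(*)$ for the extension $A[1/p]\to B[1/p]$. It is $T(1)$-acyclic by Proposition 5.4.

For the first term, let $Q$ be a connective $\mathbb E_2$-ring in which $p$ is nilpotent. Then $K(X_R\otimes Q)$ is $T(1)$-acyclic by (F1). By Lemmas 3.1 and 3.3, so is the ring $K(\widetilde{\mathcal D}\otimes\mathrm{Perf}(Q))\otimes_kr$. This ring maps to $\mathcal F(Q)$. Hence $\mathcal F(\Lambda)$ is $T(1)$-acyclic for every $\mathbb E_1$-algebra $\Lambda$ over such a $Q$.

Write $\mathrm{End}(\mathbb S/p)$ as a filtered colimit of compact $\mathbb E_1$-rings $\Lambda_i$ in which $p$ is nilpotent. A compact $\mathbb E_1$-ring is a perfect bimodule over itself, because the fiber of its multiplication corepresents derivations [Lu, §7.3.5]. So $p$ is nilpotent in the $\mathbb E_2$-center
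$$Z_i=\mathrm{End}_{\Lambda_i\otimes\Lambda_i^{op}}(\Lambda_i).$$
The ring $\Lambda_i$ is an algebra over $Q=\tau_{\ge0}Z_i$. Thus every $\mathcal F(\Lambda_i)$ is $T(1)$-acyclic, and so is their colimit $\mathcal F(\mathrm{End}(\mathbb S/p))$. ∎

## 7. The counterexample

**Proof of Theorem B(3).** Put $\Gamma=C_{\ell^2}$ and $G=\Gamma/C_\ell$. Let $A=\mathbb Z^{t\Gamma}$ and $B=\mathbb Z^{tC_\ell}$. Then $\pi_*A=\mathbb Z/\ell^2[u^{\pm1}]$ with $|u|=-2$.

Let $\mathcal R=\mathrm{Fun}(B\Gamma,\mathrm{Perf}(\mathbb Z_\ell))$. In the quotient of $\mathcal R$ by the ideal $\mathrm{Perf}(\mathbb Z_\ell[\Gamma])$, the spectrum of maps from the unit to $M$ is $M^{t\Gamma}$ [NS, §I.3]. Since $\ell^2=0$ there, each $M$ becomes a retract of $M/\ell^2$. The latter is built from finitely many trivial modules $\mathbb F_\ell$. So the unit generates the quotient, and we have an exact sequence
$$\mathrm{Perf}(\mathbb Z_\ell[\Gamma])\to\mathcal R\to\mathrm{Perf}(A)$$
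whose second functor is symmetric monoidal. It sends the algebra $V=\prod_G\mathbb Z_\ell$ to $B$. Hence $B$ is perfect over $A$ and $B\otimes_AB\simeq\prod_GB$.

The periodicity sequence $0\to\mathbb Z_\ell\to V\to V\to\mathbb Z_\ell\to0$ defines a class $c\in\pi_{-2}A$ whose cofiber lies in $\mathrm{Thick}(B)$. This class is inflated from $G$, so $\ell c=0$ and hence $c^2=0$. Therefore $A\in\mathrm{Thick}(B)$, and $B$ is faithful. The map $A\to B^{hG}$ becomes an equivalence after tensoring with the perfect module $B$, so it is an equivalence. Thus $A\to B$ is a faithful $G$-Galois extension.

Consider the idempotent
$$e=1-[V]/\ell\in K_0(\mathcal R)[1/\ell].$$
It maps to zero in $K_0(B)[1/\ell]$. The order of $G$ is invertible in both localizations under consideration. So in each case it suffices to show that $e$ is nonzero in the localized $K$-theory of $A$.

*Height zero.* The character at a generator of $\Gamma$ is a homomorphism $K_0(\mathcal R)\otimes\mathbb Q\to\mathbb Q_\ell$ which sends $e$ to $1$. It kills the image of $K_0(\mathbb Z_\ell[\Gamma])$, because that group is generated by the free module. So $e\neq0$ in $K_0(A)\otimes\mathbb Q$.

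*Height one, with $p\ne\ell$.* The rings $\mathbb Z_\ell$ and $\mathbb Z_\ell[\Gamma]$ are henselian local with the same residue field. By rigidity [Ga], induction $K(\mathbb Z_\ell)\to K(\mathbb Z_\ell[\Gamma])$ is a $T(1)$-equivalence. Since $e$ has rank zero, the projection formula shows that $e$ annihilates $\pi_*L_{T(1)}K(\mathbb Z_\ell[\Gamma])$.

If $e$ vanished in $\pi_0L_{T(1)}K(A)$, the localization sequence would give $e=e^2=0$ in $\pi_0L_{T(1)}K(\mathcal R)$. But an embedding $\mathbb Z_\ell\subset\mathbb C$ maps this group to
$$\pi_0L_{T(1)}K(\mathbb C[\Gamma])=K_0(\mathbb C[\Gamma])\otimes\mathbb Z_p,$$
where the equality is Suslin's theorem [Su]. There $e$ is nonzero, because its character is nonzero. ∎

## References

[AR] C. Ausoni, J. Rognes, *The chromatic red-shift in algebraic K-theory*, Enseign. Math. 54 (2008).

[BCSY] S. Ben-Moshe, S. Carmeli, T. Schlank, L. Yanovski, *Descent and cyclotomic redshift for chromatically localized algebraic K-theory*, arXiv:2309.07123.

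[BGS] C. Barwick, S. Glasman, J. Shah, *Spectral Mackey functors and equivariant algebraic K-theory, II*, Tunis. J. Math. 2 (2020).

[BGT] A. Blumberg, D. Gepner, G. Tabuada, *Uniqueness of the multiplicative cyclotomic trace*, Adv. Math. 260 (2014).

[BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.

[BM] A. Blumberg, M. Mandell, *The homotopy groups of the algebraic K-theory of the sphere spectrum*, Geom. Topol. 23 (2019).

[BZN] D. Ben-Zvi, D. Nadler, *Nonlinear traces*, arXiv:1305.7175.

[CMM] D. Clausen, A. Mathew, M. Morrow, *K-theory and topological cyclic homology of henselian pairs*, J. Amer. Math. Soc. 34 (2021).

[CMNN1] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent in algebraic K-theory and a conjecture of Ausoni–Rognes*, J. Eur. Math. Soc. 22 (2020).

[CMNN2] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic K-theory via group actions*, Ann. Sci. Éc. Norm. Supér. 57 (2024); arXiv:2011.08233.

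[De] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).

[DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.

[Ga] O. Gabber, *K-theory of Henselian local rings and Henselian pairs*, Contemp. Math. 126 (1992).

[HSS] M. Hoyois, S. Scherotzke, N. Sibilla, *Higher traces, noncommutative motives, and the categorified Chern character*, Adv. Math. 309 (2017).

[Ku] N. Kuhn, *Tate cohomology and periodic localization of polynomial functors*, Invent. Math. 157 (2004).

[LMMT] M. Land, A. Mathew, L. Meier, G. Tamme, *Purity in chromatically localized algebraic K-theory*, J. Amer. Math. Soc. 37 (2024).

[Lu] J. Lurie, *Higher Algebra*, 2017.

[Ma] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).

[MNN] A. Mathew, N. Naumann, J. Noel, *On a nilpotence conjecture of J. P. May*, J. Topol. 8 (2015).

[NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).

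[Ro] J. Rognes, *Galois extensions of structured ring spectra*, Mem. Amer. Math. Soc. 192 (2008), no. 898.

[Su] A. Suslin, *On the K-theory of local fields*, J. Pure Appl. Algebra 34 (1984).

[Ta] G. Tabuada, *$\mathbb A^1$-homotopy invariance of algebraic K-theory with coefficients and du Val singularities*, Ann. K-Theory 2 (2017).

[Th] R. Thomason, *Algebraic K-theory and étale cohomology*, Ann. Sci. Éc. Norm. Supér. 18 (1985).

[TV] B. Toën, G. Vezzosi, *Caractères de Chern, traces équivariantes et géométrie algébrique dérivée*, Selecta Math. 21 (2015).
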